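# A Wilks Phenomenon and Global Central Limit Theorems for Log-concave and $k$-monotone Densities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Global errors of the maximum likelihood estimator of a decreasing density have been known to be asymptotically normal since the 1980s. For log-concave, convex and higher-order shape constraints, only rates of convergence have been available. We prove joint asymptotic normality of the log-likelihood ratio, the Hellinger loss and the $L_1$ loss of the log-concave maximum likelihood estimator, and of the $k$-monotone estimator for every $k\ge2$. The statistics are taken over the whole support, which may be unbounded. The normal approximation to the log-likelihood ratio depends on the true density only through an explicit number of degrees of freedom, and the limiting variance of the $L_1$ loss is distribution-free. The degrees of freedom can be estimated accurately enough to give confidence sets for the density and likelihood ratio tests between nested shape constraints. The main tool is a deterministic stability inequality, which shows that the influence of distant observations on the estimator decays exponentially across its knots.

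## 1 Introduction

Qualitative knowledge about a density, such as monotonicity, convexity or log-concavity, is often enough for a nonparametric maximum likelihood estimator (NPMLE) $\hat f_n$ to exist without smoothing. Inference about the whole density $f_0$ then requires the distribution of global statistics. The most basic of these is the log-likelihood ratio
$$\Lambda_n:=\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f_0(X_i)}.$$

For decreasing densities there is an extensive global theory. Asymptotic normality of the $L_1$ error is due to Groeneboom (1985) and Groeneboom, Hooghiemstra and Lopuhaä (1999). It was extended to $L_p$ errors by Kulikov and Lopuhaä (2005) and Durot (2007), and to the Hellinger loss by Lopuhaä and Musta (2019). These proofs use the description of the estimator as the slope of a concave majorant.

No such description exists for higher-order constraints. Pointwise limits were obtained by Groeneboom, Jongbloed and Wellner (2001a,b) for convex densities and by Balabdaoui, Rufibach and Wellner (2009) for log-concave densities. Balabdaoui and Wellner (2007) treated $k$-monotone densities, subject to a conjecture on spline interpolation. Global rates of convergence were given by Gao and Wellner (2009), Doss and Wellner (2016) and Kim and Samworth (2016). To our knowledge, no limit law for $\Lambda_n$ or for a global loss has been published in these models. In the Gaussian sequence model with a convex constraint, Han, Sen and Shen (2022) proved normal approximations for the likelihood ratio, standardized by its exact mean and variance.

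Chan, Ling, Tang and Yam (2022) met $\Lambda_n$ in their spacings test of shape constraints, where it equals $-nS_n$. They bounded its order for $k$-monotone and completely monotone densities and found its leading term when $k=1$. They left open the null distribution of the likelihood ratio test of 2-monotonicity against 1-monotonicity.

In this article we prove central limit theorems for $\Lambda_n$ and for the Hellinger and $L_1$ losses, for the log-concave class and the $k$-monotone classes together. In the log-concave case, for example,
$$\frac{\Lambda_n-\lambda_2d_n}{\sqrt{d_n}}\xrightarrow{d}N(0,\sigma_{2,1}^2),\qquad d_n=n^{1/5}\int\big[f_0\{(\log f_0)''\}^2\big]^{1/5},$$
with universal positive constants $\lambda_2$ and $\sigma_{2,1}$. This is a Wilks phenomenon in the sense of Fan, Zhang and Zhang (2001). It yields the null distribution sought by Chan et al. (2022), and the corresponding result for any two orders of monotonicity. The spline conjecture is not used.

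The main difficulty is to show that the estimator depends only weakly on distant data. We treat its optimality conditions as an obstacle problem and borrow three devices from elliptic equations: Caccioppoli's cut-off argument, iteration from large scales to small ones (Avellaneda and Lin, 1987), and the energy decay behind Saint-Venant's principle (Toupin, 1965). We also use the sign changes of the difference of two solutions, as in the uniqueness proof of Groeneboom et al. (2001a). The use of strong approximation follows the monotone literature.

Section 2 states the limit theorems. Section 3 puts the shape constraints in a common form. Section 4 derives tests and confidence sets, and Section 5 discusses what remains open. The proofs are in the appendices.

## 2 Global limit theory and main results

### 2.1 Definitions and main results

Let $X_1,\dots,X_n$ be independent with density $f_0$ and distribution function $F_0$. Write $Z_1<\dots<Z_n$ for the order statistics and $\mathbb F_n$ for the empirical distribution function. The Hellinger distance is given by $h^2(f,g)=\frac12\int(\sqrt f-\sqrt g)^2$.

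By Williamson (1956), the class $\mathcal F_k$ of $k$-monotone densities on $(0,\infty)$ consists of the densities
$$f(x)=\int_{[x,\infty)}\frac{(t-x)^{k-1}}{(k-1)!}\,\mu(dt),\qquad \mu\ge0. \tag{2.1}$$
Thus $\mathcal F_1$ contains the decreasing densities and $\mathcal F_2$ the convex decreasing ones. Let $\mathcal F_{lc}$ be the class of log-concave densities on $\mathbb R$.

Throughout, $\mathcal F$ is one of these classes, $f_0\in\mathcal F$, and $\hat f_n$ is the NPMLE over $\mathcal F$. When $\mathcal F=\mathcal F_{lc}$ we set $k=2$. Define
$$a:=\begin{cases}(-1)^kf_0^{(k)}/f_0,&\mathcal F=\mathcal F_k,\\ -(\log f_0)'',&\mathcal F=\mathcal F_{lc},\end{cases}\qquad q:=F_0(1-F_0).$$

**Conditions.** Let $I$ be the interior of the support of $f_0$.

- **(A)** On $I$, the density $f_0$ is $k+1$ times continuously differentiable and $a>0$.
- **(B)** For some constant $C$, we have $|f_0'|/f_0+|a'|/a\le Cf_0/q$ on $I$.
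- **(C)** For some constant $C$, we have $C^{-1}f_0\le a^{1/k}\le Cf_0/q$ on $I$.

Under these conditions the quantities
$$J:=\int_I(f_0a^2)^{\frac1{2k+1}},\qquad d_n:=n^{\frac1{2k+1}}J,\qquad \gamma:=J^{-1/2}\int_I(f_0^{k+1}a)^{\frac1{2k+1}}$$
are finite. The positive constants $\kappa_k,\tau_k,\sigma_{k,1},\sigma_{k,2},\sigma_{k,3}$ and the matrix $\Sigma_k$ below depend only on $k$. They are defined in Section 2.2.

**Theorem 2.1 (Wilks phenomenon).** *Under Conditions (A)–(C),*
$$\frac{\Lambda_n-\lambda_kd_n}{\sqrt{d_n}}\xrightarrow{d}N(0,\sigma_{k,1}^2),\qquad\text{where }\lambda_k:=\frac{2k+1}{2(2k-1)}\,\kappa_k .$$

**Theorem 2.2 (Global losses).** *Under Conditions (A)–(C),*
$$\frac{8nh^2(\hat f_n,f_0)-\kappa_kd_n}{\sqrt{d_n}}\xrightarrow{d}N(0,\sigma_{k,2}^2).$$
*If $k\ge2$, then also*
$$\sqrt n\int|\hat f_n-f_0|-\tau_k\gamma\sqrt{d_n}\xrightarrow{d}N(0,\sigma_{k,3}^2).$$
*These statistics and that of Theorem 2.1 are jointly asymptotically normal. Their limiting covariances are the entries of $\Sigma_k$, except that the covariances of the $L_1$ statistic with the other two are multiplied by $\gamma$.*

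**Remark 2.3.** The log-concave and convex estimators have the same constants. In both cases $\Lambda_n/\{nh^2(\hat f_n,f_0)\}\to20/3$ in probability. Our main interest is in $k\ge2$; the case $k=1$ is included because Section 4 needs it. For $k=1$ and a density bounded away from zero on a compact interval, the Hellinger limit is that of Lopuhaä and Musta (2019).

### 2.2 The limiting process

Let $W$ be a two-sided standard Brownian motion and put $\mathsf T_jW:=W(j+\cdot)-W(j)$. The local limit of the estimation error is a process $U$. It is accompanied by a process $R$, the limit of the integrated residuals. They satisfy
$$\mu:=U^{(k)}+dt\ge0,\quad R\ge0,\quad\int R\,d\mu=0,\quad(-1)^kR^{(k-1)}(t)=\int_0^tU-W(t)+\text{const}, \tag{2.2}$$
where $U^{(k)}$ is a distributional derivative. For $k=2$, the process $U(t)+t^2/2$ is the second derivative of the invelope of Groeneboom et al. (2001a), with drift $t^4/24$. Set
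$$\kappa_k:=\mathbb EU(0)^2,\qquad\tau_k:=\mathbb E|U(0)|,\qquad\pi_k:=\mathbb E\operatorname{sgn}U(0),$$
$$\zeta(W):=\Big(\int_0^1\big(\tfrac12U^2+R\big),\ \int_0^1U^2,\ \int_0^1|U|-\pi_kW(1)\Big).$$

**Theorem 2.4.** *Almost surely, (2.2) has exactly one solution on $\mathbb R$ with $\int_{-T}^T(U^2+R)=o(T^{5/2})$. This solution is stationary, and $U(0)$, $R(0)$ and $\zeta(W)$ have moments of all orders. Moreover:*

1. *There are $c,C>0$ such that, for all $\ell\ge1$,*
$$\big\|\zeta(W)-\mathbb E\{\zeta(W)\mid W(t),|t|\le\ell\}\big\|_2\le C\exp(-c\ell^{1/7}).$$
2. *We have $\mathbb EU(0)=0$, $\ \mathbb P\{U(0)=0\}=0$ and $\mathbb ER(0)=\kappa_k/(2k-1)$.*
3. *The series $\Sigma_k:=\sum_{j\in\mathbb Z}\operatorname{Cov}\{\zeta(W),\zeta(\mathsf T_jW)\}$ converges absolutely. Its diagonal entries $\sigma_{k,1}^2,\sigma_{k,2}^2,\sigma_{k,3}^2$ are strictly positive.*

### 2.3 Densities satisfying the conditions

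The bound on $f_0'$ in (B) is the condition of Csörgő and Révész (1978) for quantile processes. The conditions allow unbounded support, and they allow $f_0$ to vanish or diverge at an endpoint. Each of the following examples can be checked from the orders shown.

| Class | Density | Order of $f_0/q$ | Order of $a^{1/k}$ |
|---|---|---|---|
| $\mathcal F_{lc}$ | normal | $1+\lvert x\rvert$ | $1$ |
| $\mathcal F_{lc}$ | logistic | $1$ | $e^{-\lvert x\rvert/2}$ |
| $\mathcal F_{lc}$ | Gumbel | $1+e^{-x}$ | $e^{-x/2}$ |
| $\mathcal F_{lc}$ | gamma, shape $>1$ | $1+1/x$ | $1/x$ |
| $\mathcal F_{lc}$ | beta, both parameters $>1$ | $1/\{x(1-x)\}$ | $1/\{x(1-x)\}$ |
| every $\mathcal F_k$ | finite exponential mixture | $1+1/x$ | $1$ |
| every $\mathcal F_k$ | gamma, shape $<1$ | $1+1/x$ | $1+1/x$ |
| every $\mathcal F_k$ | $\beta(1+x)^{-\beta-1}$, $\beta>0$ | $1/x$ | $1/(1+x)$ |

For a normal density, $d_n=\sqrt5\,(2\pi)^{2/5}n^{1/5}$.

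## 3 Log-likelihood ratio for shape-constrained densities

Let $\mathsf N:=n\mathbb F_n$ and $\nu:=nF_0$, viewed as measures, and let $\theta:=\hat f_n/f_0$ on $I$. Define
$$d\mathcal L:=\log\theta\,d\mathsf N-n(\hat f_n-f_0)\,dx,\qquad d\mathcal H:=n\big(\hat f_n^{1/2}-f_0^{1/2}\big)^2dx.$$
Then $\mathcal L(\mathbb R)=\Lambda_n$ and $\mathcal H(\mathbb R)=2nh^2(\hat f_n,f_0)$. We also express $\Lambda_n$ as the mass of a nonnegative measure $\mathcal E$. This extends the decomposition used for $k=1$ in Appendix F of Chan et al. (2022).

### 3.1 $k$-monotone densities

Put $g_0:=(-1)^kf_0$ and $\hat g:=(-1)^k\hat f_n$. Let $\mu_0$ and $\hat\mu$ be the measures representing $f_0$ and $\hat f_n$ in (2.1). Define
$$G_n(t):=\int_{(0,t]}\frac{(t-x)^{k-1}}{(k-1)!}\Big\{dx-\frac{d\mathbb F_n(x)}{\hat f_n(x)}\Big\},\qquad d\mathcal E:=\big(\log\theta-1+\theta^{-1}\big)\,d\mathsf N+nG_n\,d\mu_0 .$$
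The characterization of the NPMLE (Balabdaoui and Wellner, 2010) states that $G_n\ge0$, with equality on the support of $\hat\mu$. For $k=1$ this is the usual characterization of the left-continuous Grenander estimator.

### 3.2 Log-concave densities

Put $g_0:=-\log f_0$ and $\hat g:=-\log\hat f_n$. Let $\mu_0:=g_0''\,dx$ on $I$ and $\hat\mu:=\hat g''$ on $(Z_1,Z_n)$. With $\hat F_n$ the distribution function of $\hat f_n$, define
$$G_n(t):=\int_{-\infty}^t(\mathbb F_n-\hat F_n),\qquad d\mathcal E:=(\theta\log\theta-\theta+1)\,d\nu+nG_n\,d\mu_0 .$$
Dümbgen and Rufibach (2009, Section 2) show that $\hat f_n$ has support $[Z_1,Z_n]$ and that $\hat g$ is piecewise linear there. They also show that $G_n\ge0$, with equality on the support of $\hat\mu$ and outside $(Z_1,Z_n)$.

### 3.3 A common form

**Lemma 3.1.** *In both cases $\mathcal E\ge0$ and $\mathcal E(\mathbb R)=\Lambda_n$. On $(Z_1,Z_n)$,*
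$$d\mathcal L-d\mathcal E=-n\big\{(-1)^k(\hat g-g_0)\,dG_n^{(k-1)}+G_n\,d\mu_0\big\}. \tag{3.1}$$

The proof of the limit theorems divides most of $I$ into about $d_n$ cells. On each cell, rescaled versions of $\hat g-g_0$ and $G_n$ nearly solve (2.2). A stability inequality couples them to $(U,R)$, with errors whose sum over all cells is $o_p(\sqrt{d_n})$. On the remaining set we bound $\mathcal L+\mathcal H$ from above directly, and Lemma 3.1 bounds $\mathcal L$ from below. Thus the behavior of the NPMLE near the ends of its support need not be determined.

## 4 Calibration of tests and confidence sets

The centering in Theorem 2.1 involves $f_0^{(k)}$, and it must be estimated with error $o_p(\sqrt{d_n})$. This can be done from the NPMLE.

Let $b_n:=n^{-1/(6k+3)}$ and $t_i:=\lceil n/(1+e^{-ib_n})\rceil$. For integers $i$ with $|i|b_n\le\frac{2k}{2k+1}\log n$, put $K_i:=(Z_{t_i},Z_{t_{i+1}}]$ and $n_i:=t_{i+1}-t_i$. With $|K_i|$ the length of $K_i$, define
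$$\hat a_i:=\begin{cases}n\hat\mu(K_i)/n_i,&\mathcal F=\mathcal F_k,\\ \hat\mu(K_i)/|K_i|,&\mathcal F=\mathcal F_{lc},\end{cases}\qquad\hat d_n:=\sum_{i:\,n_i>0}\big(n_i\hat a_i^2|K_i|^{2k}\big)^{\frac1{2k+1}}.$$

**Theorem 4.1.** *Under Conditions (A)–(C), $\hat d_n=d_n+o_p(\sqrt{d_n})$.*

**Corollary 4.2 (Confidence sets).** *Let $z$ be the $1-\alpha$ quantile of $N(0,1)$. Under Conditions (A)–(C), each of the sets*
$$\Big\{f\in\mathcal F:\sum_{i=1}^n\log\frac{\hat f_n(X_i)}{f(X_i)}\le\lambda_k\hat d_n+z\sigma_{k,1}\hat d_n^{1/2}\Big\},\qquad\Big\{f\in\mathcal F:8nh^2(\hat f_n,f)\le\kappa_k\hat d_n+z\sigma_{k,2}\hat d_n^{1/2}\Big\}$$
*contains $f_0$ with probability tending to $1-\alpha$.*

In the next result, a second subscript gives the order of monotonicity. The class $\mathcal F_\infty$ consists of the completely monotone densities.

**Corollary 4.3 (Nested shape constraints).** *Let $1\le k<l<\infty$, and let $f_0\in\mathcal F_l$ satisfy Conditions (A)–(C) for the orders $k$ and $l$. Then*
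$$\frac{1}{\sigma_{k,1}\hat d_{n,k}^{1/2}}\Big\{\sum_{i=1}^n\log\frac{\hat f_{n,k}(X_i)}{\hat f_{n,l}(X_i)}-\lambda_k\hat d_{n,k}+\lambda_l\hat d_{n,l}\Big\}\xrightarrow{d}N(0,1).$$
*The same holds for $l=\infty$, without the term $\lambda_l\hat d_{n,l}$, if $f_0\in\mathcal F_\infty$ satisfies the conditions for the orders $k$ and $2k+1$.*

**Remark 4.4.** The case $(k,l)=(1,2)$ is the problem posed by Chan et al. (2022), who suggested that it suffices to study the Grenander term. That term does determine the fluctuations, which have order $n^{1/6}$. However, the convex estimator contributes a term of the larger order $n^{1/5}$ to the centering. In general, $\lambda_l\hat d_{n,l}$ cannot be dropped when $l\le2k$.

## 5 Discussion

The global behavior of the log-concave and $k$-monotone estimators is governed by one stationary process for each $k$. Its constants depend on neither $f_0$ nor $n$, so they can be tabulated once. We have not evaluated them numerically or studied finite-sample accuracy. Since $d_n$ grows slowly, the normal approximation may require large samples.

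The results hold for a fixed, strictly curved $f_0$. We do not claim uniform level or coverage over the class, and densities with $a=0$, such as the Laplace density in $\mathcal F_{lc}$, are not covered. Nor do we treat the bootstrap, the number of knots, or the limit law of $\Lambda_n$ for $\mathcal F_\infty$.

## Appendix A Proofs for Section 2.2

In this appendix $c$, $C$ and $L_0$ are positive constants depending only on $k$, unless stated otherwise, and $L_0$ is sufficiently large. TV denotes total variation. Bounds on a function with jumps apply to both one-sided limits.

### A.1 Regularity for a deterministic problem

On an open interval containing $0$, let $\alpha,\beta$ be measurable with values in $[1/2,2]$, and let $V$ be right-continuous with left limits. We call $(u,r)$ a *solution with data* $(\alpha,\beta,V)$ if
$$\mu:=u^{(k)}+\alpha\,dt\ge0,\quad r\ge0,\quad\int r\,d\mu=0,\quad(-1)^kr^{(k-1)}(t)=\int_0^t\beta u-V(t)+\text{const}. \tag{A.1}$$
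If $\phi$ has compact support and $\phi^{(k-1)}$ has bounded variation, integration by parts gives
$$\int r\,d\phi^{(k-1)}=\int\beta u\phi\,dt+\int V\,d\phi. \tag{A.2}$$

Write $e(S):=\int_{-S}^S(u^2+r)$. We use two definitions.

- The path $V$ is *$L$-tame* if $|V(t')-V(t)|\le\max(L,|t|)^{1/2}$ whenever $|t'-t|\le1$.
- A solution on a neighborhood of $[-L,L]$ is *$L$-regular* if $|u^{(j)}|+|r^{(j)}|\le L^{k+3}$ on $[-L,L]$ for $0\le j<k$, and $\mu$ gives positive mass to every open subinterval of $[-L,L]$ of length $L^{6/7}$.

**Lemma A.1.** *Suppose that $u^{(k)}\ge-2$ on $(t_0-2\ell,t_0+2\ell)$, and that $|u|\le A$ there outside a set of measure $\ell/2$. For $0\le j<k$, the supremum norm and total variation of $u^{(j)}$ on $[t_0-\ell,t_0+\ell]$ are at most $C(A+\ell^k)\ell^{-j}$. One may take $A^2=2\ell^{-1}\int_{t_0-2\ell}^{t_0+2\ell}u^2$.*

*Proof.* By scaling, assume $t_0=0$ and $\ell=1$. The function $v:=u+2t^k/k!$ has a nondecreasing $(k-1)$th derivative. Each of $(-2,-1)$, $(-1,1)$ and $(1,2)$ contains $k$ points, at mutual distances at least $1/(4k)$, where $|v|\le C(A+1)$.

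A divided difference of order $k-1$ is an average of $v^{(k-1)}/(k-1)!$. The two outer groups of points and monotonicity therefore give $|v^{(k-1)}|\le C(A+1)$ on $[-1,1]$. Divided differences in the middle group bound each lower derivative at one point, and integration bounds it on $[-1,1]$. The total variation bounds follow, using monotonicity when $j=k-1$. The last assertion is Chebyshev's inequality. ∎

**Lemma A.2.** *Let $L_0\le L\le T/4$. Let $(u,r)$ be a solution on $(-T,T)$ with $V$ $L$-tame and $e(T)\le T^{5/2}$. Then $e(2L)\le CL^{7/3}$. The solution is $L$-regular, and the bound $L^{k+3}$ can be replaced by $CL^{k+2}$.*

*Proof.* We first show that, for $L\le S\le T$,
$$e(S)\le S^{5/2}\quad\Longrightarrow\quad e(S/2)\le CS^{7/3}\le(S/2)^{5/2}. \tag{A.3}$$
Take a smooth $\chi\ge0$, equal to $1$ on $[-S/2,S/2]$ and supported in $[-3S/4,3S/4]$, with $|\chi^{(j)}|\le CS^{-j}$. Use $\phi=\chi u$ in (A.2). Since $\int r\,d\mu=0$,
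$$\int\chi(\beta u^2+\alpha r)=-\int V\,d(\chi u)+\sum_{j=1}^k\binom kj\int r\chi^{(j)}u^{(k-j)}.$$
Lemma A.1 with $\ell=S^{5/6}$ gives $|u^{(k-j)}|\le CS^{5j/6}$ on the support of $\chi$. The sum is therefore at most $CS^{-1/6}e(S)\le CS^{7/3}$.

Let $\psi_i(t):=(1-|t-i|)_+$, $i\in\mathbb Z$, which is a partition of unity. The oscillation of $V$ on unit subintervals of $(-S,S)$ is at most $\omega:=S^{1/2}$. Lemma A.1 with $\ell=1$ and the Cauchy–Schwarz inequality give
$$\Big|\int V\,d(\chi u)\Big|=\Big|\sum_i\int\{V-V(i)\}\,d(\psi_i\chi u)\Big|\le C\omega\big\{S+(S\textstyle\int_{-S}^Su^2)^{1/2}\big\}. \tag{A.4}$$
This is at most $CS^{9/4}$, which proves (A.3). Apply (A.3) with $S=T,T/2,\dots$, down to the value in $[4L,8L)$. We obtain $e(2L)\le CL^{7/3}$.

Lemma A.1 with $\ell=L$ now gives $|u^{(j)}|\le CL^k$ on $[-L,L]$. By (A.1), $r^{(k-1)}$ oscillates by at most $CL^k$ on each unit subinterval. There, $r$ and its first $k-1$ derivatives are within $CL^k$ of those of a polynomial of degree less than $k$. Since $r\ge0$ and $\int_{-L}^Lr\le CL^{7/3}$, equivalence of norms on polynomials gives $|r^{(j)}|\le CL^{k+2}$.

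Finally, suppose that $\mu$ vanishes on an open subinterval of $[-L,L]$ of length $\ell$. Then $u^{(k)}\le-1/2$ there. Testing this inequality against a smooth bump of width $\ell$ gives $c\ell\le\ell^{1/2-k}e(2L)^{1/2}$. Hence $\ell\le CL^{7/9}<L^{6/7}$. ∎

### A.2 Stability

The next lemma assumes no agreement between the two solutions at the ends of the interval.

**Lemma A.3.** *Let $L\ge L_0$. For $i=1,2$, let $(u_i,r_i)$ be an $L$-regular solution with data $(1,1,V_i)$. Suppose that $|V_1-V_2|\le\varepsilon\le1$ on $[-L,L]$, and put $\eta:=L^C\{\varepsilon^{2/3}+\exp(-cL^{1/7})\}$. Then*
$$\sup_{[-1,1]}|r_1-r_2|+\Big|\int_0^1(u_1^2-u_2^2)\Big|\le\eta .$$
*If $k\ge2$ or $\varepsilon=0$, then also $\|u_1-u_2\|_{L_2(-1,1)}\le\eta$.*

*Proof.* Put $w:=u_1-u_2$, $Q:=r_1-r_2$ and $E:=V_1-V_2$.

*The case $k\ge2$.* The complementarity conditions give
$$Q\,w^{(k)}=-r_1\mu_2-r_2\mu_1\le0. \tag{A.5}$$
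Also, $Q\le0$ holds $\mu_1$-almost everywhere and $Q\ge0$ holds $\mu_2$-almost everywhere. Since $Q$ is continuous, it has at least $k$ zeros in every interval $K\subset[-L,L]$ of length $\ell:=kL^{6/7}$.

By Rolle's theorem, each of $Q,\dots,Q^{(k-2)}$ vanishes somewhere in $K$, and $Q^{(k-1)}$ takes both a nonpositive and a nonnegative value. By (A.1), the oscillation of $Q^{(k-1)}$ on $K$ is at most $\int_K|w|+2\varepsilon$. Hence
$$\sup_K|Q^{(k-j)}|\le\ell^{j-1}\Big(\int_K|w|+2\varepsilon\Big),\qquad1\le j\le k. \tag{A.6}$$

Let $N$ be a large integer depending only on $k$. For $1\le i\le L/(N\ell)$, put $I_i:=[-iN\ell,iN\ell]$ and $y_i:=\|w\|_{L_2(I_i)}$. Divide $I_i$ into intervals of length $\ell$. Since $\ell\ge\sqrt L$, (A.6) gives
$$\|Q^{(k-j)}\|_{L_2(I_i)}\le\ell^j(y_i+3\varepsilon).$$

For $i\ge2$, take a smooth $\chi\ge0$, equal to $1$ on $I_{i-1}$ and supported in $I_i$, with $|\chi^{(j)}|\le C(N\ell)^{-j}$. Multiply (A.5) by $\chi$ and integrate by parts $k$ times. Since $(-1)^kQ^{(k)}=w-E'$ as distributions,
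$$0\ge\int\chi w^2+\int E\,(\chi w)'+(-1)^k\sum_{j=1}^k\binom kj\int w\chi^{(j)}Q^{(k-j)}.$$
For $N$ large enough, this yields
$$y_{i-1}^2\le\tfrac14y_i(y_i+3\varepsilon)+C\varepsilon\int_{I_i}(|w|+|w'|). \tag{A.7}$$

On any interval of length $b$,
$$\int|w'|\le18b^{-1}\int|w|+b\,\mathrm{TV}(w').$$
Indeed, the first and last thirds each contain a point where $|w|\le3b^{-1}\int|w|$, and $w'$ differs from the slope between these points by at most $\mathrm{TV}(w')$.

Regularity and $u_i^{(k)}\ge-1$ give $\mathrm{TV}(w')\le L^C$ on $[-L,L]$. If $\varepsilon>0$, divide $I_i$ into intervals with lengths between $\varepsilon^{1/3}$ and $2\varepsilon^{1/3}$. The last term in (A.7) is then at most $L^C(\varepsilon^{2/3}y_i+\varepsilon^{4/3})$. Thus, for all $\varepsilon\in[0,1]$,
$$y_{i-1}^2\le\tfrac12y_i^2+L^C\varepsilon^{4/3}.$$
There are at least $cL^{1/7}$ steps, and every $y_i$ is at most $L^C$. Hence $y_1\le\eta$. The other bounds follow from (A.6) and the Cauchy–Schwarz inequality, after enlarging $C$.

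*The case $k=1$.* We argue as in Marshall (1970). The function $\Gamma_i:=V_i+t^2/2-r_i$ is convex, with $\Gamma_i'=u_i+t$ and $\Gamma_i''=\mu_i$. On the support of $\mu_1$ we have $\Gamma_2-\Gamma_1\le\varepsilon$. On each gap of that support, $\Gamma_2-\Gamma_1$ is convex. The support has points of $[-L,L]$ on both sides of $[-1,1]$, so the inequality holds on $[-1,1]$.

By symmetry, $|\Gamma_1-\Gamma_2|\le\varepsilon$ there. Hence $|Q|\le2\varepsilon$, and $w=0$ almost everywhere if $\varepsilon=0$. Integration by parts bounds $|\int_0^1(u_1+u_2)\,d(\Gamma_1-\Gamma_2)|$ by $L^C\varepsilon$. ∎

### A.3 Proof of Theorem 2.4

**Existence and uniqueness.** Let $V$ be continuous with $V(0)=0$, and suppose that its oscillation on $[t,t+1]$ is $o(|t|^{1/2})$ as $|t|\to\infty$. Let $L(V)$ be the least integer $L\ge L_0$ for which $V$ is $L$-tame on $\mathbb R$.

We first solve a periodic problem. For an integer $T$, write $V(t)=c_Tt+V_T(t)$ on $[-T,T]$, where $V_T$ is continuous and $2T$-periodic. Minimize
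$$\tfrac12\int v^2+\int V_T\,dv,$$
with integrals over one period, among periodic $v$ with mean zero and $\mu:=v^{(k)}+dt\ge0$. These functions correspond to the nonnegative measures $\mu$ of mass $2T$ on the circle. That set is weakly compact, and the criterion is continuous and strictly convex. So there is a unique minimizer $v$, and it depends continuously on $V$.

Let $r_T$ be the periodic function with $(-1)^kr_T^{(k-1)}=\int_0^tv-V_T+\text{const}$ and $\min r_T=0$. By the periodic form of (A.2), the derivative of the criterion from $\mu$ toward another admissible measure $\tilde\mu$ is $\int r_T\,d(\tilde\mu-\mu)$. This is nonnegative for every $\tilde\mu$, so $\int r_T\,d\mu=0$. Hence $(u_T,r_T)$, with $u_T:=v+c_T$, is a solution on $(-T,T)$ with data $(1,1,V)$.

Taking $\phi=v$ in (A.2) gives $\int(v^2+r_T)=-\int V_T\,dv$. For large $T$, both $|c_T|$ and the unit oscillations of $V_T$ are at most $CT^{1/2}$. The argument for (A.4) then gives $\int_{-T}^T(u_T^2+r_T)\le CT^2$.

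Apply Lemma A.2 on $(t_0-T/2,t_0+T/2)$, for fixed $t_0$ and large $T$. Then apply Lemma A.3 with $\varepsilon=0$ and $L$ arbitrarily large. It follows that $u_T$ is Cauchy locally in $L_2$ and $r_T$ is Cauchy locally uniformly. The associated measures converge vaguely, so the limit $(U,R)$ solves (2.2) with $V$ in place of $W$. It inherits the bound $e(2L)\le CL^{7/3}$ for $L\ge L(V)$.

Lemma A.2 applies to every translate of any solution with $e(T)=o(T^{5/2})$. Lemma A.3 therefore gives uniqueness. We record three consequences:

- The solution is $L$-regular for every $L\ge L(V)$.
- Shifting $V$ shifts the solution.
- Replacing $V(t)$ by $V(t)+bt$ replaces $(U,R)$ by $(U+b,R)$.

**Moments and part 1.** Let $V$ be a Brownian motion plus a deterministic function that vanishes at $0$ and has Lipschitz constant at most $|b|$. From now on, constants may depend on $b$. A union bound over unit intervals gives $\mathbb P\{L(V)>L\}\le Ce^{-cL}$. Regularity then gives moments of all orders for $\zeta(V)$, and for $U^{(j)}(0)$ and $R^{(j)}(0)$ with $j<k$.

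Suppose that two such paths $V_1,V_2$ agree on $(-\ell,\ell)$. When both $L(V_i)\le\ell/2$, use Lemma A.3 with $\varepsilon=0$. On the complementary event, use the moment bounds. This gives
$$\|\zeta(V_1)-\zeta(V_2)\|_2\le C\exp(-c\ell^{1/7}). \tag{A.8}$$
Part 1 follows by resampling the increments of $W$ outside $[-\ell,\ell]$.

**Part 2.** Take expectations of the increment over $[0,1]$ of the last equation in (2.2). Stationarity gives $\mathbb EU(0)=0$.

Next suppose that $\{R=0\}$ has positive Lebesgue measure. Almost everywhere on this set $R^{(k-1)}=0$. So $W$ agrees with a locally Lipschitz function on a set of positive measure. At each density point $t$ of that set,
$$\varepsilon^{-1}\operatorname{Leb}\{t'\in[t,t+\varepsilon]:|W(t')-W(t)|\le\varepsilon^{3/4}\}\to1\qquad(\varepsilon\downarrow0).$$
For fixed $t$, the left side has expectation $O(\varepsilon^{1/4})$. Fatou's lemma and Fubini's theorem show that $\{R=0\}$ is almost surely null. On the open set $\{R>0\}$ we have $U^{(k)}=-1$, so $U$ has only countably many zeros there. By stationarity, $\mathbb P\{U(0)=0\}=0$. In particular, $\kappa_k$ and $\tau_k$ are positive.

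For $\ell>0$, let $(U_\ell,R_\ell)$ be the solution driven by the Brownian motion $\ell^{-1/2}W(\ell\,\cdot)$. Put
$$\tilde U(t):=\ell^{-1/2}U_\ell(t/\ell),\qquad\tilde R(t):=\ell^{k-1/2}R_\ell(t/\ell).$$
Then $\tilde R\ge0$ and $(-1)^k(\tilde R-R)^{(k)}=\tilde U-U$. Integration by parts gives
$$\tfrac12\int_0^T(\tilde U^2-U^2)\ge\int_0^TU(\tilde U-U)=\int_0^T(\tilde R-R)(d\mu-dt)+B_T\ge-\int_0^T(\tilde R-R)\,dt+B_T,$$
where the boundary term $B_T$ is bounded in $L_1$. Take expectations, divide by $T$ and let $T\to\infty$. We find that
$$\tfrac12\ell^{-1}\kappa_k+\ell^{k-1/2}\,\mathbb ER(0)$$
is minimized at $\ell=1$. Differentiation gives $\kappa_k=(2k-1)\mathbb ER(0)$.

**Part 3.** Absolute convergence follows from part 1. Let $\Psi$ be a centered coordinate of $\zeta$, and suppose that its diagonal entry in $\Sigma_k$ is zero. Then $\operatorname{Var}\sum_{j=1}^N\Psi(\mathsf T_jW)=o(N)$.

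Fix $b\in\mathbb R$ and an integer $\ell\ge1$, and let $M(W):=\exp\{bW(\ell)-b^2\ell/2\}$. The sum $\sum_{j=1}^NM(\mathsf T_jW)$ has variance $O(N)$. The covariance of the two sums is therefore $o(N)$, which means that
$$\sum_{j\in\mathbb Z}\mathbb E\{M(W)\Psi(\mathsf T_jW)\}=0. \tag{A.9}$$

By the Cameron–Martin formula, weighting by $M(W)$ adds drift $b$ on $[0,\ell]$. Let $\psi(b)$ be the mean of $\Psi$ when drift $b$ is added on the whole line. By (A.8), the $j$th term of (A.9) differs from $\psi(b)\mathbf 1\{0\le j<\ell\}$ by at most
$$C\exp\{-c\min(|j|,|j-\ell|)^{1/7}\}.$$
Thus $\ell\psi(b)$ stays bounded as $\ell\to\infty$, and so $\psi(b)=0$ for every $b$.

On the other hand, the drift replaces $(U,R)$ by $(U+b,R)$. For the three coordinates, $\psi(b)+\psi(-b)$ therefore equals
$$b^2,\qquad2b^2,\qquad\mathbb E|U(0)+b|+\mathbb E|U(0)-b|-2\tau_k .$$
Each is positive for large $b$, a contradiction. ∎

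## Appendix B Proofs for Sections 2.1 and 3

Constants may now depend on $f_0$. We abbreviate "with probability tending to one" by w.h.p. The notation $X=O^*(b)$ means that w.h.p. $|X|\le b(\log n)^C$, simultaneously for all points and indices under consideration.

*Proof of Lemma 3.1.* Nonnegativity and (3.1) follow from the definitions.

In the $k$-monotone case, (2.1) and Fubini's theorem give $\int G_n\,d\mu_0=1-\int\theta^{-1}d\mathbb F_n$. Hence $\mathcal E(\mathbb R)=\Lambda_n$.

In the log-concave case, $G_n$ vanishes outside $(Z_1,Z_n)$. Two integrations by parts give
$$\int\log\theta\,d(\mathbb F_n-\hat F_n)=\int G_n\,d(\mu_0-\hat\mu)=\int G_n\,d\mu_0 .$$
Also $\int(\theta\log\theta-\theta+1)\,dF_0=\int\log\theta\,d\hat F_n$. Adding these identities gives $\mathcal E(\mathbb R)=\Lambda_n$. ∎

### B.1 Scales, blocks and cells

Put $D:=n^{1/(2k+1)}$. On $I$, define
$$s:=(nf_0a^2)^{-\frac1{2k+1}},\qquad\rho:=\frac q{f_0},\qquad m:=\frac\rho s,\qquad p:=f_0s,\qquad\delta:=(np)^{-1/2}=as^k.$$
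Here $s$ is the length scale of the estimator and $\delta$ is the scale of its relative error. The length $\rho$ is the scale on which $f_0$ and $a$ vary. Since $m^{2k+1}=nq(a\rho^k)^2$, Condition (C) gives
$$cDq\le m\le C(nq)^{\frac1{2k+1}},\qquad p\le C/D,\qquad\delta\le Cm^{-k}. \tag{B.1}$$

The coordinate $y:=\log\{F_0/(1-F_0)\}$ maps $I$ onto $\mathbb R$, with $dy=dx/\rho$ and $q\asymp e^{-|y|}$. Thus $d_n=\int dx/s=\int m\,dy$ is finite, and $\gamma\le1$ by the Cauchy–Schwarz inequality.

By Condition (B), the logarithms of $f_0,a,q,\rho,s,m,p,\delta$ are Lipschitz in $y$, uniformly in $n$. Consequently, if $|x-x_0|\le c\rho(x_0)$, then $x\in I$ and each such function $v$ satisfies
$$v(x)/v(x_0)=1+O\{|x-x_0|/\rho(x_0)\}. \tag{B.2}$$

The *blocks* are the sets $\{i<y\le i+1\}$ for integers $|i|\le2\log n$. The complement $\mathcal O$ of their union has $F_0(\mathcal O)\le Cn^{-2}$. A block is *good* if $m\ge D^{0.45}$ somewhere on it, and *bad* otherwise.

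Starting from the left end of each good block, lay down consecutive *cells* $A_j=(x_j,x_j+s(x_j)]$ for as long as they fit. Number all cells $1,\dots,j_n$ from left to right, and let $\mathcal B$ be their union. A subscript $j$ on $s$, $m$ or $p$ denotes the value at $x_j$.

A good block contains $O(m)$ cells, and $\int_{A_j}dx/s=1+O(1/m_j)$. Using also $dF_0=p\,dx/s$ and (B.1), we obtain
$$\int_{I\setminus\mathcal B}\frac{dx}s=O^*(D^{0.45}),\qquad F_0(\mathcal B^c)=O^*(D^{-0.55}),\qquad\sum_jm_j^{-2/3}=O^*(D^{1/3}). \tag{B.3}$$
Since $\int_I\sqrt p\,dx/s=\gamma\sqrt{d_n}$, the same estimates give
$$j_n=d_n+o(\sqrt{d_n}),\qquad\sum_jp_j\to1,\qquad\sum_j\sqrt{p_j}=\gamma\sqrt{d_n}+o(1). \tag{B.4}$$

Finally, apply Bernstein's inequality to the intervals whose endpoints are $i/n$-quantiles of $F_0$. It follows that w.h.p., for all intervals $A$,
$$|\mathsf N(A)-\nu(A)|\le C\big\{\sqrt{\nu(A)\log n}+\log n\big\}. \tag{B.5}$$

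### B.2 An upper bound for the likelihood

**Lemma B.1.** *Let $S$ be a deterministic set consisting of $\mathcal O$ and at most one subinterval of each block. Then w.h.p.*
$$\mathcal L(S)+\mathcal H(S)\le C(\log n)^2\Big(\log n+\int_{S\cap I}\frac{dx}s\Big).$$

*Proof.* W.h.p. $\mathcal O$ contains no observation. In that case $(\mathcal L+\mathcal H)(\mathcal O)\le2\nu(\mathcal O)\le1$.

On the blocks, $f_0\ge n^{-C}$ and $\rho\ge n^{-C}$. In the $k$-monotone case, $\hat f_n(x)\le1/x\le C/\rho(x)$. In the log-concave case, $\sup\hat f_n$ is almost surely eventually bounded by a constant (Cule and Samworth, 2010, Lemma 3). Hence w.h.p. $\theta\le n^C$ on the blocks.

Split $S\setminus\mathcal O$ into intervals $A$ of length at most $c\min(s,\rho)$. At most $C(\log n+\int_{S\cap I}dx/s)$ intervals are needed. It suffices to prove $(\mathcal L+\mathcal H)(A)\le C(\log n)^2$ for all of them.

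On $A$, replace $g_0$ by its Taylor polynomial of degree $k-1$, and let $f_*$ be the corresponding approximation of $f_0$. Put $\theta_*:=f_*/f_0$. Then
$$\eta:=\sup_A|\theta_*-1|\le Ca|A|^k\le\tfrac12,\qquad\eta^2\nu(A)\le C.$$
Let $z:=\frac12\log(\hat f_n/f_*)$ and $d\nu_*:=\sqrt{\theta_*}\,d\nu$. Direct calculation gives
$$\tfrac12(\mathcal L+\mathcal H)(A)=\Big[\int_A\log\sqrt{\theta_*}\,d\mathsf N-\int_A(\sqrt{\theta_*}-1)\,d\nu\Big]+\Big[\int_Az\,d\mathsf N-\int_A(e^z-1)\,d\nu_*\Big].$$
The exponential of the first bracket has expectation at most $1$. So w.h.p. that bracket is at most $2\log n$ for every $A$.

With level sets taken in $A$, the second bracket equals
$$\int_0^\infty\{\mathsf N(z>t)-e^t\nu_*(z>t)\}\,dt+\int_0^\infty\{e^{-t}\nu_*(z<-t)-\mathsf N(z<-t)\}\,dt.$$
Each level set is a union of at most $k$ intervals. Indeed, $z$ is concave in the log-concave case. In the other case, $\hat f_n-bf_*$ has a monotone $(k-1)$th derivative for every constant $b$.

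For $A'\subset A$ we have $|\nu_*(A')-\nu(A')|\le\eta\nu(A')\le C\sqrt{\nu(A')}$. Hence (B.5) holds for the level sets with $\nu_*$ in place of $\nu$. If $v\le2n$ is the $\nu_*$-measure of the level set, either integrand is at most
$$C(\sqrt{v\log n}+\log n)-(1-e^{-t})v\le C\min\{n,(1+1/t)\log n\}.$$
For $t>C\log n$, the first integrand vanishes and the second is at most $2ne^{-t}$. Integration gives the bound $C(\log n)^2$. ∎

Take $S=\mathbb R$. By Lemma 3.1, w.h.p.
$$\mathcal E(\mathbb R)+\mathcal H(\mathbb R)\le CD(\log n)^2. \tag{B.6}$$

### B.3 Local regularity of the NPMLE

Fix $x_0\in I$ and evaluate $s,m,p,\delta$ at $x_0$. With $x=x_0+st$, define
$$u(t):=\frac{(\hat g-g_0)(x)}{s^kg_0^{(k)}(x_0)},\qquad r(t):=ns\,g_0^{(k)}(x_0)\,G_n(x),\qquad\alpha(t):=\frac{g_0^{(k)}(x)}{g_0^{(k)}(x_0)},$$
$$Y(t):=n\delta\{(\mathbb F_n-F_0)(x)-(\mathbb F_n-F_0)(x_0)\}.$$

In the log-concave case, $\theta=e^{-\delta u}$. We set
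$$\varsigma:=-1,\qquad\beta:=\frac{f_0(x)}{f_0(x_0)}\cdot\frac{1-e^{-\delta u}}{\delta u},\qquad V:=\varsigma Y,$$
where the last factor of $\beta$ is $1$ when $u=0$. In the $k$-monotone case, $\hat f_n-f_0=(-1)^k\delta f_0(x_0)u$. We set
$$\varsigma:=(-1)^k,\qquad\beta:=\frac{f_0(x_0)}{\hat f_n(x)},\qquad V(t):=\varsigma\int_0^t\beta\,dY.$$

Differentiating $G_n$ and using Section 3 shows that (A.1) holds on any interval where $x\in(Z_1,Z_n)$. Let $T:=c_0m$. We choose $c_0$ so small that (B.2) applies for $|t|<2T$, and $\alpha$ and $f_0(x)/f_0(x_0)$ lie in $[0.9,1.1]$ there. On this range,
$$d\mathcal H\ge c\min(u^2,\delta^{-2})\,dt,\qquad d\mathcal E\ge nG_n\,d\mu_0=\alpha r\,dt. \tag{B.7}$$

**Lemma B.2.** *Let $L:=(\log n)^{14}$. W.h.p., for every $x_0$ in the closure of a good block, $(u,r)$ is an $L$-regular solution, with the derivative bound $CL^{k+2}$.*

*Proof.* We work on the event where (B.5) and (B.6) hold. We have $m\ge cD^{0.45}$, and $nq\ge cm^{2k+1}$ for $|t|<2T$. By (B.5), this window lies in $(Z_1,Z_n)$.

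Put $M:=D^{0.35}$. Then $M=o(T)$ and $\delta M^k\le C(M/m)^k\to0$. By (B.6) and (B.7), the subset of the window where $|u|>M^k$ has measure at most
$$CD(\log n)^2M^{-2k}\le M/2.$$
Lemma A.1 with $\ell=M$ gives $|u|\le CM^k$ on $(-T,T)$. Hence $\delta u\to0$ uniformly and $\beta\in[1/2,2]$ there. A second use of (B.6) and (B.7) gives
$$e(T)\le CD(\log n)^2\le T^{5/2}.$$

By (B.5), $Y$ oscillates by at most $C\sqrt{\log n}$ on unit intervals. The same holds for $V$. In the $k$-monotone case this follows by integration by parts, because $\beta$ is bounded and monotone. Thus $V$ is $L$-tame, and Lemma A.2 applies. ∎

**Lemma B.3.** *We have $\mathcal E(\mathcal B^c)+\mathcal H(\mathcal B^c)=O^*(D^{0.45})$ and $\sqrt n\int_{\mathcal B^c}|\hat f_n-f_0|=o_p(1)$.*

*Proof.* The set $\mathcal B$ is a union of $O(\log n)$ intervals. Integrate (3.1) by parts $k$ times over each of them. Since $(\hat g-g_0)^{(k)}=\hat\mu-\mu_0$ and $G_n\,d\hat\mu=0$, only boundary terms remain. For $k=1$, this uses the left-continuity of $\hat g$ and the right-continuity of $G_n$.

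The boundary terms have the form $\pm n(\hat g-g_0)^{(j)}G_n^{(k-1-j)}$. In local coordinates at the endpoint they equal $\pm u^{(j)}(0)r^{(k-1-j)}(0)$, which is $O^*(1)$ by Lemma B.2. Hence $\mathcal L(\mathcal B)=\mathcal E(\mathcal B)+O^*(1)$.

The total masses of $\mathcal L$ and $\mathcal E$ agree, so $\mathcal L(\mathcal B^c)=\mathcal E(\mathcal B^c)+O^*(1)$. The first assertion now follows from Lemma B.1 and (B.3). For the second,
$$\sqrt n\int_{\mathcal B^c}|\hat f_n-f_0|\le n^{-1/2}\mathcal H(\mathcal B^c)+2\{F_0(\mathcal B^c)\mathcal H(\mathcal B^c)\}^{1/2}=O^*(D^{-0.05}).\qquad∎$$

### B.4 Coupling with the limiting process

By Komlós, Major and Tusnády (1975), the sample can be constructed together with a Brownian bridge $\mathbb B$ so that w.h.p.
$$\sup_x\big|n(\mathbb F_n-F_0)(x)-\sqrt n\,\mathbb B(F_0(x))\big|\le C\log n .$$
After enlarging the probability space, there is a two-sided Brownian motion $\mathbb W$ such that
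$$\varsigma\,\mathbb B(F_0(x))=\int_{-\infty}^x\sqrt{f_0}\,d\mathbb W-\xi F_0(x),\qquad\xi:=\int\sqrt{f_0}\,d\mathbb W .$$
For each cell, put
$$W_j(t):=s_j^{-1/2}\{\mathbb W(x_j+s_jt)-\mathbb W(x_j)\},\qquad\xi_j:=\xi\sqrt{p_j}.$$
Each $W_j$ is a standard Brownian motion. Let $(U_j,R_j)$ be the solution of (2.2) driven by $W_j$.

**Lemma B.4.** *Uniformly in $j$,*
$$\mathcal E(A_j)=\int_0^1\big\{\tfrac12(U_j-\xi_j)^2+R_j\big\}+O^*(m_j^{-2/3}),\qquad4\mathcal H(A_j)=\int_0^1(U_j-\xi_j)^2+O^*(m_j^{-2/3}).$$
*If $k\ge2$, then also*
$$\sqrt n\int_{A_j}|\hat f_n-f_0|=\sqrt{p_j}\Big\{\int_0^1|U_j-\xi_j|+O^*(m_j^{-2/3})\Big\}.$$

*Proof.* Use local coordinates at $x_0=x_j$. All bounds are on $[-L,L]$, with $L=(\log n)^{14}$. W.h.p. all the paths $W_j(t)-\xi_jt$ are $L$-tame, and $W_j=O^*(1)$. Thus $(U_j-\xi_j,R_j)$ is an $L$-regular solution with data $(1,1,W_j(t)-\xi_jt)$.

Since $\sqrt n\,\delta=p^{-1/2}$, the coupling gives
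$$\varsigma Y(t)=\int_0^t\varphi^{1/2}\,dW_j-\xi_j\int_0^t\varphi+O^*(\delta),\qquad\varphi(t):=f_0(x)/f_0(x_0).$$
By Condition (B), $\varphi-1$ has supremum norm and total variation $O(L/m)$. Also $\delta\le C/m$. Integration by parts gives $\varsigma Y(t)=W_j(t)-\xi_jt+O^*(1/m)$.

By (B.2) and Lemma B.2, both $\alpha-1$ and $\beta-1$ are $O^*(1/m)$. Hence $V=\varsigma Y+O^*(1/m)$, where in the $k$-monotone case we again use the monotonicity of $\beta$. Define
$$\tilde u(t):=u(t)+\int_0^t\frac{(t-t')^{k-1}}{(k-1)!}\{\alpha(t')-1\}\,dt',\qquad\tilde V(t):=V(t)+\int_0^t(\tilde u-\beta u).$$
Then $(\tilde u,r)$ is an $L$-regular solution with data $(1,1,\tilde V)$ and the same measure $\mu$. Moreover,
$$\tilde u=u+O^*(1/m),\qquad\tilde V(t)=W_j(t)-\xi_jt+O^*(1/m).$$
Lemma A.3 therefore compares $(\tilde u,r)$ with $(U_j-\xi_j,R_j)$, with $\eta=O^*(m^{-2/3})$.

It remains to express the three quantities through $(u,r)$. On the cell,
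$$\theta-1=\varsigma\delta u\{1+O^*(1/m)\},\qquad d\nu=\delta^{-2}\varphi\,dt .$$
In the $k$-monotone case, $d\mathsf N=d\nu+\delta^{-1}dY$, and $\log\theta-1+\theta^{-1}$ has supremum norm and total variation $O^*(\delta^2)$. Replacing $\mathsf N$ by $\nu$ in $\mathcal E(A_j)$ thus costs $O^*(\delta)$. In both cases, Taylor expansion gives
$$\mathcal E(A_j)=\int_0^1(\tfrac12u^2+r),\qquad4\mathcal H(A_j)=\int_0^1u^2,\qquad\sqrt{n/p_j}\int_{A_j}|\hat f_n-f_0|=\int_0^1|u|,$$
each up to $O^*(1/m)$. ∎

### B.5 Proofs of Theorems 2.1 and 2.2

For a centered square-integrable functional $\Psi$ of $W$, let $\Psi^{[\ell]}$ be its conditional expectation given the path on $[-\ell,\ell]$. Call $\Psi$ *local* if it has a finite fourth moment and $\|\Psi-\Psi^{[\ell]}\|_2\le C\exp(-c\ell^{1/7})$. The centered coordinates of $\zeta$ are local. So is $\int_0^1U$, by the proof of (A.8).

**Lemma B.5.**

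1. *For every centered square-integrable $\Psi$, we have $\sum_jp_j\Psi(W_j)=o_p(1)$.*
2. *Consider finitely many sums $\sum_jw_j\Psi(W_j)$, each with a local $\Psi$ and with weights $w_j=d_n^{-1/2}$ or $w_j=\sqrt{p_j}$. They are jointly asymptotically normal with mean zero. The limiting covariance of the sums for $\Psi$ and $\Psi'$ is $\sum_{i\in\mathbb Z}\mathbb E\{\Psi(W)\Psi'(\mathsf T_iW)\}$, multiplied by $\gamma$ if their weights are of different types.*

*Proof.* For $1\le\ell\le2D^{0.1}$, (B.2) shows that $[x_j-\ell s_j,x_j+\ell s_j]$ meets at most $C\ell$ cells. So the sequence $\Psi^{[\ell]}(W_j)$ is $C\ell$-dependent. Part 1 follows because $\max p_j\to0$, $\sum p_j\to1$ and $\|\Psi-\Psi^{[\ell]}\|_2\to0$.

For part 2, note that $\sum w_j^2\to1$ and $\max w_j^2\le C/D$. For $\ell\le D^{0.1}$,
$$\Big\|\sum_jw_j(\Psi^{[2\ell]}-\Psi^{[\ell]})(W_j)\Big\|_2\le C\sqrt\ell\exp(-c\ell^{1/7}).$$
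Sum this bound over dyadic values up to $D^{0.1}$, and bound the remainder by the triangle inequality. The $L_2$ error from replacing $\Psi$ by $\Psi^{[\ell]}$ then vanishes as $n\to\infty$ and afterwards $\ell\to\infty$. The asserted covariances are also the limits of those of the truncations. So we may assume that $\Psi=\Psi^{[\ell]}$ for a fixed $\ell$.

Fix $i$. If $A_j$ and $A_{j+i}$ lie in the same block, then
$$W_{j+i}(t)=v^{-1/2}\{W_j(b+vt)-W_j(b)\},$$
with $(b,v)\to(i,1)$ and $w_{j+i}/w_j\to1$, uniformly in $j$. A square-integrable functional of this transformed Brownian motion is $L_2$-continuous in $(b,v)$, as one sees by approximating it with bounded continuous functionals.

Only $O(\ell^2\log n)$ dependent pairs lie in different blocks, and their contribution is negligible. By (B.4), the covariances therefore have the stated limits. Since $\sum w_j^4\to0$, the central limit theorem for arrays with a fixed dependence range (Orey, 1958) completes the proof. ∎

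*Proof of Theorems 2.1 and 2.2.* By Lemma B.5,
$$\sum_j\int_0^1\{(U_j-\xi_j)^2-U_j^2\}=-2\xi\sum_j\sqrt{p_j}\int_0^1U_j+\xi^2\sum_jp_j=O_p(1).$$
Write $\zeta=(\zeta_1,\zeta_2,\zeta_3)$. Lemmas 3.1, B.3 and B.4, together with (B.3), give
$$\Lambda_n=\sum_j\zeta_1(W_j)+o_p(\sqrt{d_n}),\qquad8nh^2(\hat f_n,f_0)=\sum_j\zeta_2(W_j)+o_p(\sqrt{d_n}).$$

For the $L_1$ loss, let $k\ge2$ and use the inequality
$$\big||v-b|-|v|+b\operatorname{sgn}v\big|\le2|b|\,\mathbf 1\{|v|\le|b|\}.$$
We have $\max_j|\xi_j|=o_p(1)$ and $\mathbb P\{U(0)=0\}=0$. Apply part 1 of Lemma B.5 to the centered versions of $\int_0^1\operatorname{sgn}U$ and $\int_0^1\mathbf 1\{|U|\le\varepsilon\}$, and then let $\varepsilon\downarrow0$. This gives
$$\sum_j\sqrt{p_j}\int_0^1\big(|U_j-\xi_j|-|U_j|\big)=-\pi_k\xi+o_p(1).$$
The Itô isometry, (B.2) and (B.3) give $\xi=\sum_j\sqrt{p_j}\,W_j(1)+o_p(1)$. Hence, by Lemmas B.3 and B.4,
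$$\sqrt n\int|\hat f_n-f_0|=\sum_j\sqrt{p_j}\,\zeta_3(W_j)+o_p(1).$$

By Theorem 2.4, $\mathbb E\zeta(W)=(\lambda_k,\kappa_k,\tau_k)$. The centerings now follow from (B.4), and the joint normal limit follows from part 2 of Lemma B.5. ∎

## Appendix C Proofs for Section 4

*Proof of Theorem 4.1.* Let $\hat\ell_i$ be the $i$th summand of $\hat d_n$, and put $\ell_i:=\int_{K_i}dx/s$. Since $b_n=D^{-1/3}$, there are $O^*(D^{1/3})$ summands, and
$$n_i\asymp nb_ne^{-|i|b_n}\ge cD^{2/3}.$$
By (B.5), w.h.p. $q\asymp e^{-|i|b_n}$ on $K_i$ and $\nu(K_i)=n_i\{1+O^*(n_i^{-1/2})\}$. Thus $K_i$ has length of order $b_n$ in the coordinate $y$. With $m$ and $\delta$ evaluated anywhere in $K_i$,
$$\ell_i\asymp b_nm,\qquad n_i\asymp\ell_i\delta^{-2}.$$
Outside $\bigcup_iK_i$ we have $nq\le CD$. By (B.1), that set contributes at most $CD^{1/3}$ to $d_n$.

*Intervals whose closure meets only good blocks.* Here $\ell_i\ge cD^{0.1}$ and $n_i\ge c\ell_i^2$. Lemma B.2, applied to $u^{(k-1)}$ at both endpoints, gives
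$$\hat\mu(K_i)=\mu_0(K_i)\{1+O^*(1/\ell_i)\}.$$
Replacing $\hat\mu(K_i)$ by $\mu_0(K_i)$ and $n_i$ by $\nu(K_i)$ therefore changes $\hat\ell_i$ by $O^*(1)$.

The function $1/s$ is $D$ times a product of powers of $f_0$ and $g_0^{(k)}$. The modified summand is $|K_i|$ times the same expression, evaluated at the averages of these two functions over $K_i$. Both functions vary by a factor $1+O(b_n)$ on $K_i$. In a Taylor expansion about the averages, the linear terms integrate to zero. So the modified summand is $\ell_i\{1+O(b_n^2)\}$, and the total error from these intervals is $O^*(D^{1/3})$.

*The remaining intervals.* Let $K_i^+$ be concentric with $K_i$ and twice as long, and put $H_i:=\mathcal H(K_i^+)$. The intervals $K_i^+$ lie in $(Z_1,Z_n)$ and have bounded overlap. They also lie in the bad blocks and their neighbors, where $m\le CD^{0.45}$. By Lemmas B.2 and B.3, the sum of $\ell_i+H_i$ over these indices is $O^*(D^{0.45})$.

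Use local coordinates at the midpoint of $K_i$, so that $K_i$ becomes $(-\ell,\ell]$ with $\ell\asymp\ell_i$. Since $\ell\delta^{-2}\ge cD^{2/3}$, we have $H_i/\ell=o(\delta^{-2})$. By (B.7), Lemma A.1 applies with $A=C(H_i/\ell)^{1/2}$. It gives
$$\mu([-\ell,\ell])\le C\big(\ell+H_i^{1/2}\ell^{1/2-k}\big).$$
Consequently,
$$\hat\ell_i\le C\ell\,\{\mu([-\ell,\ell])/\ell\}^{\frac2{2k+1}}\le C\big(\ell_i+H_i^{\frac1{2k+1}}\big)\le C(\ell_i+1+H_i).$$

Combining the two cases gives $\hat d_n-d_n=O^*(D^{0.45})=o_p(\sqrt{d_n})$. ∎

*Proof of Corollaries 4.2 and 4.3.* Corollary 4.2 follows from Theorems 2.1, 2.2 and 4.1 by Slutsky's theorem.

The log-likelihood ratio in Corollary 4.3 equals $\Lambda_{n,k}-\Lambda_{n,l}$. For finite $l$, Theorems 2.1 and 4.1 give
$$\Lambda_{n,l}-\lambda_l\hat d_{n,l}=O_p(d_{n,l}^{1/2})=o_p(d_{n,k}^{1/2}).$$
For $l=\infty$, the inclusions $f_0\in\mathcal F_\infty\subset\mathcal F_{2k+1}$ give
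$$0\le\Lambda_{n,\infty}\le\Lambda_{n,2k+1}=O_p(n^{1/(4k+3)})=o_p(d_{n,k}^{1/2}).$$
In both cases the result follows from Theorems 2.1 and 4.1 for the order $k$. ∎

## References

Avellaneda, M. and Lin, F.-H. (1987). Compactness methods in the theory of homogenization. *Comm. Pure Appl. Math.* 40.

Balabdaoui, F., Rufibach, K. and Wellner, J. A. (2009). Limit distribution theory for maximum likelihood estimation of a log-concave density. *Ann. Statist.* 37.

Balabdaoui, F. and Wellner, J. A. (2007). Estimation of a $k$-monotone density: limit distribution theory and the spline connection. *Ann. Statist.* 35.

Balabdaoui, F. and Wellner, J. A. (2010). Estimation of a $k$-monotone density: characterizations, consistency and minimax lower bounds. *Stat. Neerl.* 64.

Chan, K. C. G., Ling, H. K., Tang, C.-F. and Yam, S. C. P. (2022). Likelihood-based spacings goodness-of-fit statistics for univariate shape-constrained densities. arXiv:2211.13272.

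Csörgő, M. and Révész, P. (1978). Strong approximations of the quantile process. *Ann. Statist.* 6.

Cule, M. and Samworth, R. (2010). Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density. *Electron. J. Stat.* 4.

Doss, C. R. and Wellner, J. A. (2016). Global rates of convergence of the MLEs of log-concave and $s$-concave densities. *Ann. Statist.* 44.

Dümbgen, L. and Rufibach, K. (2009). Maximum likelihood estimation of a log-concave density and its distribution function: basic properties and uniform consistency. *Bernoulli* 15.

Durot, C. (2007). On the $L_p$-error of monotonicity constrained estimators. *Ann. Statist.* 35.

Fan, J., Zhang, C. and Zhang, J. (2001). Generalized likelihood ratio statistics and Wilks phenomenon. *Ann. Statist.* 29.

Gao, F. and Wellner, J. A. (2009). On the rate of convergence of the maximum likelihood estimator of a $k$-monotone density. *Sci. China Ser. A* 52.

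Groeneboom, P. (1985). Estimating a monotone density. *Proc. Berkeley Conference in Honor of Jerzy Neyman and Jack Kiefer*, Vol. II.

Groeneboom, P., Hooghiemstra, G. and Lopuhaä, H. P. (1999). Asymptotic normality of the $L_1$ error of the Grenander estimator. *Ann. Statist.* 27.

Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001a). A canonical process for estimation of convex functions: the "invelope" of integrated Brownian motion $+\,t^4$. *Ann. Statist.* 29.

Groeneboom, P., Jongbloed, G. and Wellner, J. A. (2001b). Estimation of a convex function: characterizations and asymptotic theory. *Ann. Statist.* 29.

Han, Q., Sen, B. and Shen, Y. (2022). High dimensional asymptotics of likelihood ratio tests in the Gaussian sequence model under convex constraints. *Ann. Statist.* 50.

Kim, A. K. H. and Samworth, R. J. (2016). Global rates of convergence in log-concave density estimation. *Ann. Statist.* 44.

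Komlós, J., Major, P. and Tusnády, G. (1975). An approximation of partial sums of independent RV's and the sample DF. I. *Z. Wahrsch. Verw. Gebiete* 32.

Kulikov, V. N. and Lopuhaä, H. P. (2005). Asymptotic normality of the $L_k$-error of the Grenander estimator. *Ann. Statist.* 33.

Lopuhaä, H. P. and Musta, E. (2019). A central limit theorem for the Hellinger loss of Grenander-type estimators. *Stat. Neerl.* 73.

Marshall, A. W. (1970). Discussion of Barlow and van Zwet's paper. In *Nonparametric Techniques in Statistical Inference*. Cambridge University Press.

Orey, S. (1958). A central limit theorem for $m$-dependent random variables. *Duke Math. J.* 25.

Toupin, R. A. (1965). Saint-Venant's principle. *Arch. Rational Mech. Anal.* 18.

Williamson, R. E. (1956). Multiply monotone functions and their Laplace transforms. *Duke Math. J.* 23.
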